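# THE SPEED OF ONE-DIMENSIONAL DIFFUSION-LIMITED AGGREGATION (DLA): CRITICAL EXPONENT AND GENERAL INITIAL DISTRIBUTIONS

Claude

*Autonomous unpublished manuscript*

An aggregate $\mathbb Z\cap[0,R(t)]$ grows into a gas of independent random walks. It gains one site whenever a particle steps onto it, and all particles on the new site leave the gas. The initial occupation numbers are i.i.d. with an arbitrary distribution of finite mean $\mu$. We show that $R(t)/t$ converges a.s. to a constant $Z(\mu)$ which depends on this distribution only through $\mu$. The function $Z$ is continuous, it is positive exactly when $\mu>1$, and $Z(\mu)\sim(\mu-1)/3$ as $\mu\downarrow1$. When $\mu=1$ and the variance is finite, we find the scaling limit of $t^{-2/3}R(t)$, which does depend on the variance. This solves a problem of Kesten and Sidoravicius and proves a conjecture of Elboim, Nam and Sly.

**1. Introduction.** We study the growth model of Kesten and Sidoravicius (2008). At time 0 there are $N_x$ white particles at each site $x\ge1$. The $N_x$ are i.i.d., with mean $\mu\in(0,\infty)$ and variance $\sigma^2\in[0,\infty]$. The particles perform independent continuous-time simple symmetric random walks with jump rate 1. (A jump rate $D$ multiplies all speeds by $D$.) The front starts at $R(0)=0$. When a white particle jumps from $R(t-)+1$ to $R(t-)$, the front advances by one. That particle then turns black, as do all white particles at the new position of the front. Black particles have no further influence. The time of the $k$th jump of $R$ is denoted by $\tau_k$, and $\tau_0=0$.

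Kesten and Sidoravicius proved that $R(t)$ is of order $\sqrt t$ if $\mu<1$ and $\sigma<\infty$. For finer subcritical results in closely related models, see Dembo and Tsai (2019) and Blore, Flynn and Hambly (2026). For Poisson $N_x$, Kesten and Sidoravicius conjectured linear growth at high density, and their Open Problem 2 asks for the exponent with which the speed vanishes at the critical density.

Two later results concern the Poisson case. Sly (2021) proved that $R(t)/t$ has a positive limit for every $\mu>1$. Elboim, Nam and Sly (2020) found the scaling limit of $t^{-2/3}R(t)$ for $\mu=1$. A heuristic argument of Sidoravicius and Ráth (2017) had predicted the speed $(\mu-1)/2$ near criticality. Elboim, Nam and Sly announced that the correct constant is $1/3$. They deferred the proof to a companion paper which, as far as we know, has not appeared. They also stated, as their Conjecture 1, what should happen for general initial distributions of finite variance: linear growth for $\mu>1$, and a scaling limit depending on $\sigma$ for $\mu=1$.

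Here are our results. The first needs no moment beyond the mean.

THEOREM 1. *There is a continuous nondecreasing function $Z$ on $(0,\infty)$, zero on $(0,1]$ and strictly positive on $(1,\infty)$, such that for every initial distribution with mean $\mu$,*
$$\lim_{t\to\infty}\frac{R(t)}t=Z(\mu)\qquad a.s.$$

THEOREM 2. *The speed satisfies*
$$\lim_{\mu\downarrow1}\frac{Z(\mu)}{\mu-1}=\frac13 .$$
*In particular, the critical exponent in Open Problem 2 of Kesten and Sidoravicius (2008) exists and equals 1.*

To state the critical result, let $B$ be a standard Brownian motion and consider nonnegative continuous solutions of
$$\xi(x)=\xi_0+\sigma B(x)-ax+\int_0^x\frac{dy}{\xi(y)},\qquad x\ge0.\tag{1.1}$$
Solutions are pathwise unique because $1/\xi$ is decreasing in $\xi$. If $a=0$ and $\sigma>0$, then $\xi/\sigma$ is a Bessel process of dimension $1+2/\sigma^2$ [Revuz and Yor (1999), Chapter XI]. Existence for $a\neq0$, $\sigma>0$ follows from Girsanov's theorem. If $a=\sigma=\xi_0=0$, then $\xi(x)=\sqrt{2x}$.

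THEOREM 3. *Assume $\mu=1$ and $\sigma<\infty$. Let $\xi$ solve (1.1) with $\xi_0=a=0$, and put $\Theta(x)=2\int_0^x\xi(y)\,dy$. Then, as $t\to\infty$,*
$$\{t^{-2/3}R(st)\}_{s\ge0}\Longrightarrow\{\Theta^{-1}(s)\}_{s\ge0}$$
*in the topology of locally uniform convergence. In particular, if there is exactly one particle per site, then $t^{-2/3}R(t)\to(9/32)^{1/3}$ in probability.*

REMARK 1. The limit in Theorem 3 equals $\int_0^sV$, where $V=1/(2\,\xi\circ\Theta^{-1})$. By Itô's formula, $V$ starts at $\infty$ and, while finite, solves
$$dV=(4\sigma^2-4)V^4\,ds+2\sigma V^{5/2}\,d\widetilde B$$
for a Brownian motion $\widetilde B$. This is the equation conjectured by Elboim, Nam and Sly. For $\sigma^2>2$ it explodes, and Theorem 3 also says how the solution is continued. The subcritical part of their conjecture is contained in Theorems 2 and 3 of Kesten and Sidoravicius (2008), so the whole conjecture follows.

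REMARK 2. For Poisson $N_x$ with $\mu=1+at^{-1/3}$, the conclusion of Theorem 3 holds with $\sigma=1$ and this value of $a$ in (1.1). This critical window was also announced by Elboim, Nam and Sly. It follows from Lemma 4 with $k_n=0$ and the last step in the proof of Theorem 3.

Here is the idea of the proofs. Let $m(t)$ be the number of particles missing from a gas of unit density in front of the aggregate. We show that when $m$ is large, a step of the front takes time $2m$ on average and blackens on average $1/m$ particles besides the one which caused it. Conservation of mass then forces $m$, as a function of the *position* of the front, to follow (1.1). The time spent is $2\int m\,dR$. For $\sigma=a=1$ the invariant law of (1.1) has mean $3/2$, and this produces the constant $1/3$.

Mass balance is the basis of Theorem 2 of Kesten and Sidoravicius (2008) and of Dembo and Tsai (2019). Counting the extra black particles is the heuristic of Sidoravicius and Ráth (2017). The backward-walk formula for the jump rate and its monotonicity are due to Sly (2021), and rest on an observation of Kurtz reported by Kesten and Sidoravicius. The successive improvement of estimates in Proposition 1(a) is modeled on the regularity theory of Delarue, Nadtochiy and Shkolnikov (2022) for the supercooled Stefan problem. In place of the expansions of Elboim, Nam and Sly we use the exact identity (2.3) and a convexity argument.

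We do not determine the order of $R(t)$ when $\mu=1$ and $\sigma=\infty$, beyond $R(t)=o(t)$.

Throughout, $c$ and $C$ are constants in $(0,\infty)$ which may change from line to line, and $W$ is a rate-1 simple random walk started at 0. The symbols $\mathbf P,\mathbf E$ refer to averages over $W$ and other auxiliary variables, with the path $R$ held fixed. We use freely the reflection principle, the local central limit theorem, the usual tail bounds for $W$, and Harris' inequality for monotone functions of the increments of $W$. If $I$ is an interval with endpoints $t_0<t_1$, then $F(I)$ means $F(t_1)-F(t_0)$.

**2. A reflected walk attached to the front.** In this section and the next, $R$ is a deterministic *path*. This means a right-continuous function which starts at 0, changes only by jumps of $+1$, and tends to infinity. Put
$$Y_t(s)=R(t)-R(t-s),\qquad Q_t=\max_{0\le s\le t}[W(s)-Y_t(s)],\tag{2.1}$$
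$$p(t)=\mathbf P\{Q_t=0\},\qquad m(t)=\mathbf EQ_t,\qquad \varphi_t(\lambda)=\mathbf E(1-\lambda)^{Q_t},$$
$$\ell(t)=\frac12\int_0^tp(s)\,ds,\qquad A(t)=\frac12\int_0^tp(s)^2ds,\qquad \Gamma(t)=\int_0^tp(s-)\,dR(s).$$
Adding jumps to $R$ decreases $Q_t$. In particular, $p(t)\ge c/\sqrt{t+1}$, so that $\ell(\infty)=A(\infty)=\infty$.

Reversing the increments of $W$ shows that $Q_t$ is distributed as the position at time $t$ of $W-R$ reflected at 0. This chain moves from $x$ to $x+1$ at rate $1/2$. It moves from $x$ to $(x-1)_+$ at rate $1/2$, and also at each jump of $R$. Apply its forward equation to the functions $x$, $x(x+1)$ and $(1-\lambda)^x$, $0<\lambda<1$. This gives
$$m(t)=\ell(t)-R(t)+\Gamma(t),\tag{2.2}$$
$$t=2\int_0^tm(s-)\,dR(s)+\mathbf EQ_t(Q_t+1),\tag{2.3}$$
$$d\ell=\frac\lambda2\varphi_t(\lambda)\,dt+[\varphi_{t-}(\lambda)-p(t-)]\,dR-\frac{1-\lambda}\lambda\,d\varphi_t(\lambda).$$
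By (2.2), $m$ jumps only downward, and by at most 1. The last identity, with $\lambda=|I|^{-1/2}$, shows that for a closed interval $I$ of length $|I|>1$,
$$\ell(I)\le\varphi_I\,[2\sqrt{|I|}+R(I)],\qquad\text{where }\varphi_I=\sup_{t\in I}\varphi_t(|I|^{-1/2}).\tag{2.4}$$

For $H\ge1$, we call a time $t$ *$H$-controlled* if
$$m(t-s)\le H+\sqrt{Y_t(s)}\qquad\text{for }0\le s\le t.$$

LEMMA 1. *If $t$ is $H$-controlled, then $\mathbf EQ_t^4\le CH^4$. Moreover, the probability that the maximum in (2.1) is attained at some $s\ge bH^2$ tends to 0 as $b\to\infty$, uniformly in $R$, $t$ and $H$.*

PROOF. Fix $s\le t$, and put $y=Y_t(s)$ and $G=H+\sqrt y$. Then $m\le G$ on $[t-s,t]$. By (2.1),
$$Y_u(T)\ge\mathbf E\max_{[0,T]}W-m(u)\qquad\text{for }T\le u.$$
Hence, for an absolute constant $C_1$, each subinterval of $[t-s,t]$ of length $C_1G^2$ contains at least $G$ jumps of $R$. It follows that $s\le C_1G(y+G)\le CH^2(1+y/H)^{3/2}$, that is,
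$$Y_t(s)\ge cH(s/H^2)^{2/3}-H.$$
For large $i$ and $2^iH^2\le s\le2^{i+1}H^2$, this bound is of order $2^{2i/3}H$. The maximum of $W$ over this range is $O(2^{i/2}H)$ in every $L^k$. Both claims follow from Markov's inequality by summing over $i$. □

By (2.3) and Lemma 1, if all times in $I$ are $H$-controlled, then
$$|I|=2\int_Im(s-)\,dR(s)+O(H^2).\tag{2.5}$$

Next let $y(\cdot)$ be a nondecreasing function with values in $\mathbb Z_+$. Put $\Delta=1+y-W$, let $\zeta$ be the first time at which $\Delta=0$, and set
$$q(T)=\mathbf P\{\zeta>T\},\qquad e(T)=\mathbf E[\Delta(T);\zeta>T].$$
For $y=Y_t$ we have $q(t)=p(t)$.

LEMMA 2. (a) *We have*
$$q(T)\le\frac{Ce(T)}{\sqrt{T+1}},\qquad e(T)\le(1+y(0))\exp\Big[C\int_0^T\frac{dy(s)}{\sqrt{s+1}}\Big].$$

(b) *For $s\le T$, $q(s)\le Cq(T)\sqrt{(T+1)/(s+1)}$. Also $\mathbf E[|W(T)|\mid\zeta>T]\le C\sqrt{T+1}$.*

(c) *If $y_0\ge1$ and $y(s)\le y_0+b\sqrt s$ for $s\le T$, then $q(T)\le C_b(y_0/\sqrt T)^\gamma$ for some $\gamma=\gamma(b)\in(0,1)$.*

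PROOF. (a) Harris' inequality gives $e(T)\ge q(T)\mathbf E(1-W(T))_+$, which is the first bound. By optional stopping, $e(T)=1+y(0)+\int_0^Tq\,dy$. Now apply Gronwall's inequality.

(b) By Harris' inequality, $\mathbf P\{\zeta>s,\ W(s)\le-\lfloor\sqrt s\rfloor\}\ge cq(s)$. From such a position the walk stays nonpositive until time $T$ with probability at least $c\sqrt{(s+1)/(T+1)}$. This proves the first bound. With $s_i=2^{-i}T$, that bound gives
$$\mathbf E[(W(2s_i)-W(s_i))^2;\zeta>T]\le s_iq(s_i)\le Cq(T)\sqrt{(T+1)s_i}.$$
Sum over $i\ge1$ by Minkowski's inequality.

(c) Let $\theta_i$ be the minimum of $4^i$ and the hitting time of $-2^i$, where $y_0\le2^i\le\sqrt T/2$. Given the past at $\theta_i$, the walk has probability at least $c(b)$ of rising by $(2b+3)2^i$ within time $4^i$, without first dropping by $2^i$. In that case $\zeta\le\theta_{i+1}\le T$. Multiply the resulting bounds over $i$. □

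**3. An upper bound for $A(t)$ and convergence of $m(t)$.** We shall see that $A(t)$ approximately counts the particles which turn black without moving the front. In this section we show that $A$ grows by about $1/m$ per step.

Fix $K\ge1$. By Lemma 1 and the Paley–Zygmund inequality, there is an $\eta_K\in(0,1/2)$ with the following property. If $t$ is $H$-controlled and $m(t)\ge H/K$, then
$$\varphi_t(\lambda)\le1-2\eta_K\qquad\text{for }1/H\le\lambda<1.\tag{3.1}$$
We call a closed interval $J$ *$(H,K)$-regular* if every $t\in J$ is $H$-controlled, $m\ge H/K$ on $J$, and
$$R(I)\le(1+\eta_K)\ell(I)+H^{1/7}\qquad\text{for all intervals }I\subset J.\tag{3.2}$$

PROPOSITION 1. (a) *Let $0<\delta\le1$ and $H\ge H_0(K,\delta)$. Then every $(H,K)$-regular interval $J$ satisfies*
$$A(J)\le C_K\,\delta H+C_{K,\delta}\,R(J)/H.$$

(b) *Consider a sequence of paths, numbers $H\to\infty$, and intervals $J=[t_0,t_1]$ such that $[t_0-2H^2,t_1]$ is $(H,K)$-regular. Assume that $R(J)/H\to\infty$ and that the oscillation of $m$ on $J$ is $o(H)$. Then*
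$$A(J)\le(1+o(1))\,R(J)/m(t_0).$$

PROOF. (a) Write $J=[t_0,t_1]$, $\Lambda=H^{1/7}$ and $h=\delta H$. Constants $C$ depend on $K$, and constants $C'$ depend on $K$ and $\delta$.

Insert (2.4) into (3.2). Since $(1+\eta_K)\varphi_I\le1-\eta_K$ by (3.1), we obtain
$$R(I)\le C[\varphi_I\sqrt{|I|}+\Lambda]\qquad\text{for }I\subset J,\ 1<|I|\le H^2.\tag{3.3}$$
Consequently, for all $I\subset J$ with $|I|\le H^2$,
$$R(I)+\ell(I)\le C[\sqrt{|I|}+\Lambda].\tag{3.4}$$

Let $t\in J$ with $t\ge t_0+h^2$. By (3.4) and Lemma 2(c), $\mathbf P\{Q_t\le x\}\le C'[(x+\Lambda)/H]^\gamma$ with $\gamma=\gamma(K)$. Averaging over a geometric variable $x$ gives
$$\varphi_t(\lambda)\le C'[(\lambda^{-1}+\Lambda)/H]^\gamma.$$
We feed this back into (3.3), and use (3.4) when $\sqrt s\le\Lambda$. For $t\in J$ with $t\ge t_0+2h^2$, the result is
$$Y_t(s)\le C'[\Lambda+s^{(1+\gamma)/2}H^{-\gamma}],\qquad s\le h^2.\tag{3.5}$$
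Apply Lemma 2(a) with $T=h^2$ and with $y$ equal to the integer part of the right-hand side of (3.5). The integral in that lemma is bounded, so
$$p(t)\le C'\Lambda/H.\tag{3.6}$$

Call such a time $t$ *quiet* if $Y_t(\Lambda^4)=0$. For quiet $t$ and $\Lambda^4\le T\le h^2$, integration by parts and (3.5) give
$$\int_0^T\frac{dY_t(s)}{\sqrt{s+1}}\le C'\big[\Lambda^{-1}+(\sqrt T/H)^\gamma\big].\tag{3.7}$$
Thus $p(t)\le C'/H$ at quiet times, by Lemma 2(a).

The times in $[t_0+2h^2,t_1]$ which are not quiet have measure at most $\Lambda^4R(J)$. By (3.6), they contribute at most $C'\Lambda^6R(J)/H^2=o(R(J)/H)$ to $A(J)$. The quiet times contribute at most $C'|J|/H^2$, which is at most $C'[R(J)/H+1]$ by (2.5). Finally, $A\le\ell$ on any interval, so by (3.4) the initial interval of length $2h^2$ contributes at most $C(\delta H+\Lambda)$. This proves (a).

(b) The estimates (3.5)–(3.7), with $\delta=1$, now hold throughout $J$. Put $M=m(t_0)\in[H/K,H]$. By (2.5),
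$$|J|=(2+o(1))MR(J).\tag{3.8}$$
In particular, $|J|/M^2\to\infty$. Choose $t$ uniformly in $J$, and put $y_t(s)=Y_t(M^2s)/M$. We claim that
$$y_t(s)\to s/2\quad\text{in probability, for each }s\ge0.\tag{3.9}$$

The event $\{t-M^2s\ge t_0\}$ has probability tending to 1. The integral of $y_t(s)$ over this event is at most $MsR(J)/|J|$, which tends to $s/2$. The random nondecreasing functions $y_t$ are therefore tight for convergence at continuity points. Let $y$ be a subsequential limit in distribution, taken left-continuous with $y(0)=0$. Then $Ey(s)\le s/2$ for every $s$.

Along deterministic sequences with $y_t\to y$, Donsker's theorem and Lemma 1 show that $Q_t/M$ converges in distribution and in mean to $\sup_s[B(s)-y(s)]$. Since $m(t)/M\to1$ uniformly on $J$, it follows that
$$\mathbf E\sup_{s\ge0}[B(s)-y(s)]=1\qquad\text{for almost every }y.\tag{3.10}$$
Take $B$ independent of $y$, and let $s^*$ be the time at which $B(s)-s/2$ is maximal. This maximum is exponential with mean 1. Hence
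$$1=E\sup_s[B(s)-y(s)]\ge E[B(s^*)-y(s^*)]\ge E[B(s^*)-s^*/2]=1.$$
So, almost surely, $s^*$ also maximizes $B-y$.

Fix a realization of $y$, put $f(s)=y(s)-s/2$, and suppose that $f(u)>f(v)$ at two continuity points $u,v>0$. With positive probability, $s^*$ is so close to $u$ that $f(s^*)>[f(u)+f(v)]/2$, while $B(v)-v/2$ is within $[f(u)-f(v)]/2$ of the maximum of $B(s)-s/2$. On this event $B(v)-y(v)>B(s^*)-y(s^*)$, a contradiction. Thus $f$ equals a constant $f_0\ge0$ on $(0,\infty)$. The left-hand side of (3.10) is then $e^{-f_0}$, so $f_0=0$. This proves (3.9).

Fix $\theta\in(0,1)$ and put $T=\theta^2H^2$. The law of $t-T$ is asymptotically the same as that of $t$, in total variation. By (3.9), therefore, the function $u(x)=\mathbf P\{Q_{t-T}<x\}$ satisfies
$$\sup_{x\ge0}|u(x)-(1-e^{-x/M})|\to0\quad\text{in probability}.$$
Use the notation of Lemma 2 with the barrier $Y_t$. The Markov property at time $T$ gives
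$$p(t)=\mathbf E[u(\Delta(T));\zeta>T]\le\frac{e(T)}M+o(1)q(T).$$
For quiet $t$, (3.7) and Lemma 2(a) give $e(T)\le1+C\theta^\gamma+o(1)$ and $q(T)\le C/(\theta H)$. Since $\theta$ is arbitrary, $(Mp(t)-1)_+\to0$ in probability on the set of quiet times. On this set $Mp(t)$ is bounded, and the other times contribute $o(R(J)/H)$ to $A(J)$, as before. So
$$A(J)\le(1+o(1))\frac{|J|}{2M^2}+o(R(J)/H),$$
and (3.8) completes the proof. □

The next proposition turns conservation of mass into a limit theorem. Consider a sequence of paths, indexed by a parameter $n\to\infty$, and integers $k_n\ge0$. Put $t_n=\tau_{k_n}$ and $x(t)=(R(t)-k_n)/n$, and let
$$J_{n,K}=\Big\{t\ge t_n:\ x(t)\le K,\ \sup_{[t_n,t]}m\le K\sqrt n\Big\}.$$

PROPOSITION 2. *Let $\beta$ be continuous with $\beta(0)=0$, and let $\xi\ge0$ be a continuous solution of $\xi(x)=\xi_0+\beta(x)+\int_0^xdy/\xi(y)$. Assume the following, for all $K\geq1$ and $\eta>0$.*

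(i) *$m(t_n)/\sqrt n\to\xi_0$, and $t_n$ is $K_0\sqrt n$-controlled for some fixed $K_0$.*

(ii) *For large $n$, $R(I)\le(1+\eta)\ell(I)+n^{1/14}$ for all intervals $I\subset J_{n,K}$.*

(iii) *Uniformly for $t\in J_{n,K}$,*
$$m(t)-m(t_n)=A(t)-A(t_n)+\sqrt n\,\beta(x(t))+o(\sqrt n).$$

*Then $d(t):=m(t)/\sqrt n-\xi(x(t))\to0$, uniformly over $t\ge t_n$ with $x(t)$ bounded.*

PROOF. It is enough to prove uniform convergence on each $J_{n,K}$. Indeed, for given $x_0$ we may take $K>x_0+1+\sup_{[0,x_0]}\xi$, and then $m$ cannot reach $K\sqrt n$ while $x(t)\le x_0$.

So fix $K\ge K_0$ and put $H=K\sqrt n$. All times in $J_{n,K}$ are $H$-controlled. By (i) and (iii), on $J_{n,K}$,
$$d(t)=\frac{A(t)-A(t_n)}{\sqrt n}-\int_0^{x(t)}\frac{dy}{\xi(y)}+o(1).\tag{3.11}$$
Also, $d(t_n)\to0$ and the jumps of $d$ are $o(1)$. Suppose that the claim fails. Then there is a $\delta>0$ such that, along a subsequence, $J_{n,K}$ contains an interval $J$ of one of two types. Either $d\ge\delta$ on $J$ and $d(J)\ge\delta/2$, or $d\le-\delta$ on $J$ and $d(J)\le-\delta/2$.

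Cut $J$ into blocks at the times $\tau_k$ with $k$ divisible by $\lfloor n^{3/4}\rfloor$. All blocks except the first and last are *full*, that is, they contain $\lfloor n^{3/4}\rfloor$ jumps. Let $x_I$ be the value of $x(t)$ at the start of the block $I$.

In the first case, $m(t)\ge\sqrt n\,[\xi(x(t))+\delta]$ on $J$. So $J$ is $(H,K/\delta)$-regular for large $n$. By Proposition 1(a), $A(I)=o(\sqrt n)$ uniformly over the blocks. By (iii), the oscillation of $m$ on each block is then $o(\sqrt n)$. By (2.5), a full block is longer than $2H^2$. Thus Proposition 1(b) applies to all full blocks but the first. It applies uniformly, because it holds along every sequence. Hence
$$\frac{A(J)}{\sqrt n}\le(1+o(1))\sum_I\frac{R(I)/n}{\xi(x_I)+\delta}+o(1).$$
The sum is a Riemann sum for the integral of $1/(\xi+\delta)$. So (3.11) gives $d(J)\le o(1)$, a contradiction.

In the second case, $\xi(x(t))\ge\delta$ and $m(t)\le\sqrt n\,\xi(x(t))$ on $J$. For a full block $I$, (2.5) gives $|I|\le(2+o(1))\sqrt n\,\xi(x_I)R(I)$, and (ii) gives $\ell(I)\ge(1-o(1))R(I)$. By Schwarz' inequality,
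$$\frac{A(I)}{\sqrt n}\ge\frac{2\ell(I)^2}{\sqrt n\,|I|}\ge(1-o(1))\frac{R(I)/n}{\xi(x_I)}.$$
Summing and using (3.11), we get $d(J)\ge-o(1)$, again a contradiction. □

We shall apply Proposition 2 to random paths. There $K_0$ will be replaced by a tight sequence and $\beta$ by processes $\beta_n$. The pair $(m(t_n)/\sqrt n,\beta_n)$ will converge in distribution, and (ii) and (iii) will hold in probability. Skorokhod's representation and passage to subsequences reduce this situation to the deterministic one.

**4. The speed near the critical density.** For $\nu>0$, the *$\nu$-process* is the counting process $R$ with stochastic intensity $\nu p(t-)/2$, where $p$ is computed from $R$ itself. It is the front for Poisson $N_x$ of mean $\nu$ [Sly (2021), Section 2]. In this section we construct $Z$ from these processes and prove Theorem 2.

We say that a counting process with intensity $\lambda(t)$ is *driven by* a unit Poisson measure $\Pi$ on $[0,\infty)^2$ if it jumps at $t$ exactly when $\Pi$ has a point $(t,y)$ with $y\le\lambda(t)$. On an enlarged space, any counting process with an intensity is driven by such a $\Pi$, whose points after any stopping time are independent of the past [Brémaud and Massoulié (1996), Lemma 4].

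Recall that $p$ increases when jumps are added. Induction over the jumps gives the following comparison. Suppose that two processes, with intensities $\rho p/2$ and $\rho'p'/2$, are driven by the same $\Pi$, and that $\rho\le\rho'$ after some time $s$. If the second process has all the jumps of the first up to time $s$, this remains true afterward. The second process also has all the jumps of the first after time $s$ if it is started afresh at $s$. The reason is that the maximum in (2.1) is then taken over a shorter range.

In particular, the $\nu$-processes started afresh at the various times form a subadditive family. By Kingman's theorem, $R(t)/t$ converges a.s. and in $L^1$ to a constant. We *define* $Z(\nu)$ to be this constant. It is nondecreasing in $\nu$.

We need one concentration inequality. Let $R$ have intensity $\lambda$, let $f$ be predictable with values in $[0,1]$, and let $0<\eta\le1$. The exponential supermartingale started at $\tau_k$ shows that, outside an event of probability $e^{-\eta y}$,
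$$\int_If\,dR\le(1+\eta)\int_If\lambda\,dt+y+1\quad\text{for all intervals }I\text{ whose first jump is at }\tau_k.\tag{4.1}$$
Note also that for the $\nu$-process, $\Gamma$ has compensator $\nu A$. Moreover, by time change, the variables $E_i=\ell(\tau_i)-\ell(\tau_{i-1})$ are i.i.d. exponential with mean $1/\nu$.

Put
$$G_k=1\vee\sup_{s<\tau_{k+1}}\big[m(s)-\sqrt{k-R(s)}\big].$$
Every time in $[\tau_k,\tau_{k+1})$ is $G_k$-controlled.

LEMMA 3. *There are absolute constants $\varepsilon_0,c,C$ such that for $\nu=1+\varepsilon$, $0<\varepsilon\le\varepsilon_0$, and all $k$ and $x\ge0$,*
$$P\{\varepsilon G_k>x\}\le C\exp[-cx^{1/7}].$$

PROOF. We take $\varepsilon_0=\eta_6/3$ and may assume that $x$ is large. For $0\le j\le k$, put
$$H_j=x/\varepsilon+\sqrt{k-j},\qquad j'=(j-\lceil H_j^2\rceil)_+.$$
Let $\mathcal E$ be the event that for all $j\le k$ and all intervals $I\subset[\tau_{j'},\tau_{j+1})$,
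$$R(I)\le(1+\eta_6)\ell(I)+H_j^{1/7},\qquad\Gamma(I)\le4A(I)+H_j^{1/7}.$$
By (4.1),
$$P\{\mathcal E^c\}\le\sum_jCH_j^2\exp[-cH_j^{1/7}]\le C\exp[-cx^{1/7}].$$

Suppose that $\mathcal E$ occurs and $\varepsilon G_k>x$. Let $t$ be the first time at which $m(t)\ge H_{R(t)}$, and put $j=R(t)\le k$ and $G=H_j$. Since $m$ has no upward jumps, $m(s)\le G+1+\sqrt{j-R(s)}$ for all $s\le t$. Let
$$t_0=\max\big(\tau_{j'},\ \sup\{s\le t:m(s)\le G/2\}\big),\qquad J=[t_0,t].$$
Then $J$ is $(3G,6)$-regular. Moreover, either $m(t_0)=G/2$, or else $R(J)=\lceil G^2\rceil$ and $m(t_0)\le3G$.

Apply Proposition 1(a) with a small absolute $\delta$. Since $\varepsilon G\ge x$ is large,
$$\Gamma(J)\le G/4+CR(J)/G\le G/4+\varepsilon R(J)/8.$$
By (2.2), in both cases,
$$\ell(J)-(1-\varepsilon/4)R(J)\ge m(t)-m(t_0)-G/4+\varepsilon R(J)/8\ge G/4.$$
Thus the random walk $U_i=\sum_{l\le i}(E_l-1+\varepsilon/4)$ satisfies
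$$U_{j+1}-\min_{i\le j+1}U_i\ge H_j/5.\tag{4.2}$$

The drift of $U$ lies between $-\varepsilon$ and $-\varepsilon/4$, so $Ee^{c\varepsilon U_1}\le1$. By time reversal and the maximal inequality, the left-hand side of (4.2) exceeds $y$ with probability at most $e^{-c\varepsilon y}$, for each fixed $j$. The oscillation of $U$ over $\lceil\varepsilon^{-2}\rceil$ consecutive indices exceeds $y$ with probability at most $Ce^{-c\varepsilon y}$. Divide the indices $j\le k$ into blocks of this length, numbered $l=0,1,\dots$ backward from $k$. In block $l$ we have $\varepsilon H_j\ge x+\sqrt l$. So the probability that (4.2) holds for some $j$ is at most $\sum_lCe^{-c(x+\sqrt l)}\le Ce^{-cx}$. □

LEMMA 4. *Let $R$ be the $\nu_n$-process, where $\sqrt n(\nu_n-1)\to a\in\mathbb R$, and let $k_n$ be deterministic. Assume that $\tau_{k_n}$ is $K_n\sqrt n$-controlled with $K_n$ tight, and that $m(\tau_{k_n})/\sqrt n\Rightarrow\xi_0$. Then $m(\tau_{k_n+\lfloor nx\rfloor})/\sqrt n$ converges in distribution, locally uniformly in $x$, to the solution of (1.1) with $\sigma=1$ and $B$ independent of $\xi_0$.*

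PROOF. We check the hypotheses of Proposition 2. Condition (i) is assumed, and (ii) follows from (4.1). The process
$$\beta_n(x)=n^{-1/2}\sum_{k_n<i\le k_n+nx}(E_i-1)$$
is independent of the past at $t_n$, and converges to $B(x)-ax$. By (2.2), uniformly on $J_{n,K}$ and in probability,
$$m(t)-m(t_n)=\Gamma(t)-\Gamma(t_n)+\sqrt n\,\beta_n(x(t))+o(\sqrt n).$$
In particular, $\Gamma(J_{n,K})/\sqrt n$ is tight.

The martingale $\Gamma-\nu_nA$ has predictable quadratic variation at most $\nu_nA$. Start it at $t_n$ and stop it when $\Gamma$ has increased by $b\sqrt n$. Its second moment is then at most $b\sqrt n+1$. By Doob's inequality, the increments of $\Gamma$ and $A$ on $J_{n,K}$ differ by $o(\sqrt n)$ in probability. This gives (iii). □

PROOF OF THEOREM 2. Let $\nu=1+\varepsilon$ with $\varepsilon\le\varepsilon_0$. By (2.3) and Lemma 1,
$$\tau_{k+1}-\tau_k\le CG_k^2.\tag{4.3}$$
So $\tau_k/k$ is bounded in $L^2$, by Lemma 3. It follows that $Z(\nu)>0$ and that $E\tau_k/k\to1/Z(\nu)$. Taking expectations in (2.3) gives
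$$\frac1{Z(\nu)}=\lim_{k\to\infty}\frac2k\sum_{i=1}^kEm(\tau_i-).$$
Since $|m(\tau_i-)-m(\tau_i)|\le1$, it suffices to show that
$$\varepsilon Em(\tau_k)\to3/2\qquad\text{whenever }\varepsilon\to0\text{ and }\varepsilon^2k\to\infty.\tag{4.4}$$

Fix $x$, and put $n=\varepsilon^{-2}$ and $k_n=k-\lfloor nx\rfloor$. By Lemmas 3 and 4, every subsequential limit in distribution of $\varepsilon m(\tau_k)$ has the form $\xi(x)$, where
$$d\xi=(1/\xi-1)\,dx+dB.$$
The law of $\xi_0$ belongs to a tight family which does not depend on $x$.

This diffusion is positive recurrent on $(0,\infty)$, with entrance boundary 0 and invariant density $4y^2e^{-2y}$. As $x\to\infty$, the law of $\xi(x)$ converges to the invariant law. The convergence is uniform for bounded $\xi_0$, because $\xi(x)$ is monotone in $\xi_0$. Hence $\varepsilon m(\tau_k)$ converges in distribution to the invariant law, whose mean is $3/2$. Lemma 3 supplies uniform integrability, and (4.4) follows. □

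By Theorem 2 and monotonicity, $Z=0$ on $(0,1]$, $Z>0$ on $(1,\infty)$, and $Z$ is continuous at 1.

LEMMA 5. *$Z$ is continuous on $(1,\infty)$.*

PROOF. Fix $\varepsilon\le\varepsilon_0$ and let $1+\varepsilon\le\nu<\nu'$. Drive the $\nu$-process $R$ and the $\nu'$-process $R'$ by the same $\Pi$. Call a jump of $R'$ which is not a jump of $R$ a *discrepancy*. Discrepancies have intensity $(\nu'p'-\nu p)/2$, and their expected number in $[0,t]$ is $[Z(\nu')-Z(\nu)]t+o(t)$.

We have $p'\ge p$ and $m'\le m$. Between discrepancies, (2.2) gives $d(m-m')\le-\frac12(p'-p)\,dt$. Put $T=1/(\nu'-\nu)$ and let $s$ be a stopping time. The integral of the discrepancy intensity, from $s$ until the next discrepancy or until $s+T$ if that comes first, is therefore at most $\nu'm(s)+1$. So the conditional probability that $(s,s+T]$ contains no discrepancy is at least $e^{-\nu'm(s)-1}$.

At most $t/T+1$ discrepancies in $[0,t]$ can be followed by such a gap. Hence the expected number of discrepancies in $[0,t]$ which occur while $m\le K$ is at most $(t/T+1)e^{\nu'K+1}$.

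The expected number of the other discrepancies is at most $\frac{\nu'}2E|\{s\le t:m(s)>K\}|$. This can only increase if we replace $R$ by the $(1+\varepsilon)$-process. For that process, (4.3) gives
$$E|\{s\le t:m(s)>K\}|\le C\sum_kE[G_k^2;\ G_k>K,\ \tau_k\le t].$$
The terms with $k>2t$ have a sum tending to 0, by Schwarz' inequality and Lemma 3, since the intensity is at most 1. By Lemma 3 again, the other terms add up to at most $\delta_K(t+1)$, where $\delta_K\to0$ as $K\to\infty$. Altogether,
$$Z(\nu')-Z(\nu)\le(\nu'-\nu)e^{\nu'K+1}+\nu'\delta_K\qquad\text{for every }K.\quad□$$

**5. The jump rate for a general initial distribution.** We return to the particle system. Particle $j$ starts at $x_j$ and has trajectory $X_j$. It is white at time $t$ exactly when $X_j>R$ on $[0,t]$. Since $\mu<\infty$, only finitely many particles visit a bounded set in a bounded time. So $R$ is well defined up to time $\lim\tau_k$. By recurrence, each $\tau_k$ is finite.

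For $f\ge0$ on $\mathbb Z$, let $f^*(y)$ be the supremum of the averages of $f$ over intervals centered at $y$. To form such maximal functions, we extend $(N_x)$ to a two-sided i.i.d. sequence. For stationary $f$, the maximal ergodic theorem gives
$$P\{f^*(0)>u\}\le2Ef(0)/u.\tag{5.1}$$

LEMMA 6. *There is a constant $C_0$, depending on the initial distribution, such that a.s. $R(t)\le C_0t$ for all large $t$.*

PROOF. We follow the proof of Theorem 1 in Kesten and Sidoravicius (2008). If $\tau_k\le t$, then distinct particles jump from $i$ to $i-1$, $1\le i\le k$, at increasing times in $[0,t]$. The law of $W(s)$ is symmetric and unimodal. So, given $(N_x)$, the expected number of particles at $i$ is at most $N^*(i)$ at all times. Thus
$$P\{\tau_k\le t\mid(N_x)\}\le\frac{(t/2)^k}{k!}\prod_{i=1}^kN^*(i).$$
By (5.1), $E\log(1+N^*(0))<\infty$. By the ergodic theorem, the product is eventually at most $C^k$. Take $t=ck$ with $c$ small and apply Borel–Cantelli. □

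For a fixed path $R$ and $x\ge1$, define
$$g_t(x)=\mathbf P\{x+W>R\text{ on }[0,t]\},$$
$$a_t(x)=\mathbf P\{x+W>R\text{ on }[0,t],\ x+W(t)=R(t)+1\},$$
and $h_t=a_t/g_t$. Time reversal gives $\sum_xa_t(x)=p(t)$. If $\Xi_t=\max_{s\le t}[R(s)-W(s)]$, then $g_t(x)=\mathbf P\{\Xi_t<x\}$, and time reversal also gives
$$\mathbf E\,\Xi_t=R(t)+m(t).\tag{5.2}$$

Let $\mathcal F_t$ be generated by $(N_x)$ and by the trajectories of the particles which are black at time $t$, each stopped when it turns black. These trajectories determine $R$ on $[0,t]$. The only information they give about the other particles is that each of them has stayed above $R$. So, given $\mathcal F_t$, the white particles are independent, and particle $j$ is at $R(t)+1$ with probability $h_t(x_j)$. Hence $R$ has $\mathcal F_t$-intensity $\rho(t-)p(t-)/2$, where
$$\rho(t)=\frac1{p(t)}\sum_{j\text{ white at }t}h_t(x_j).\tag{5.3}$$

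We shall show that $\rho(t)$ is close to $\mu$. Since $R$ depends on the particles, we need estimates which hold for all paths at once. We call a quantity *negligible* if it is $O(\exp[-t^c])$.

LEMMA 7. *The following hold uniformly over all paths, for large $t$.*

(a) *$\mathbf P\{\Xi_t=x\}\le Ct^{-1/2}\log t$ for all $x$. This remains true for any nondecreasing integer-valued function in place of $R$.*

(b) *$h_t(x)$ is nonincreasing in $x$, and $a_t(x)\le Ct^{-0.46}p(t)g_t(x)+{}$ a negligible term.*

(c) *For $f\ge0$,*
$$\frac1{p(t)}\sum_xa_t(x)f(x)\le C\sup_{r\ge\sqrt t}\frac1r\sum_{|x-R(t)|\le r}f(x).$$

PROOF. (a) Suppose that the maximum defining $\Xi_t$ is attained in $I=[u,2u]\cap[0,t]$, where $u=2^i\geq1$. Since $R$ is nondecreasing, $W\ge\min_IW$ on $[2u,t]$. This event depends only on the increments of $W$ after time $u$, and it has probability at most $C\sqrt{u/t}$. Given these increments, the maximum of $R-W$ over $I$ equals $x$ with probability at most $C/\sqrt u$. So each $I$ contributes at most $C/\sqrt t$. For $I=[0,1]$ the first of the two bounds suffices. Sum over the $O(\log t)$ intervals.

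(b) We use the switching argument of Karlin and McGregor (1959). Let $x<x'$. If independent walks from $x$ and $x'$ both stay above $R$, and the second ends at $R(t)+1$, then they meet. Exchanging them at their first meeting shows that $g_t(x)a_t(x')\le a_t(x)g_t(x')$. So $h_t$ is nonincreasing.

Now put $T=t^{0.96}$ and $d=t^{0.49}$. Consider the probability that a walk which is at $z$ at time $t-T$ stays above $R$ and ends at $R(t)+1$. Reverse time, and ignore the barrier after the reversed walk has run for time $T/2$. By Lemma 2(b) with barrier $Y_t$, this probability is at most
$$Cq(T/2)/\sqrt T\le Cp(t)\sqrt t/T=Cp(t)t^{-0.46}.$$
It is negligible if $z<R(t)-d$.

Let $\mathcal B^\pm$ be the event that $x+W$ stays above $R$ until time $t-T$ and is then at least $R(t)\pm d$. We have just bounded $a_t(x)$ by $Cp(t)t^{-0.46}\mathbf P\{\mathcal B^-\}$ plus a negligible term. Also $g_t(x)\ge\frac12\mathbf P\{\mathcal B^+\}$.

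To compare the two events, add to $W$ an independent homogeneous Poisson stream of upward jumps on $[0,t-T]$, with mean total $3d$. Call the new law $\mathbf P'$. Then $\mathbf P'\{\mathcal B^+\}\ge\frac12\mathbf P\{\mathcal B^-\}$. The logarithm of $d\mathbf P'/d\mathbf P$ is an affine function of the number of upward jumps, with slope $O(d/t)$ and $\mathbf P'$-mean $O(d^2/t)=o(1)$. It therefore exceeds 1 with negligible $\mathbf P'$-probability. So $\mathbf P'\{\mathcal B^+\}\le3\mathbf P\{\mathcal B^+\}$, up to a negligible term. This proves (b).

(c) Reverse time, and ignore the barrier after time $t/2$. We have $\mathbf P\{W(t/2)=y\}\le Ct^{-1/2}(1+|y|/\sqrt t)^{-2}$. So the expectation of $f$ at the end of the walk, given $W(t/2)$, is at most $C(1+|W(t/2)|/\sqrt t)$ times the supremum in (c). Integrate this over $\{\zeta>t/2\}$ and use both parts of Lemma 2(b). □

LEMMA 8. *Let $w=T^{0.51}$. Fix at most $w$ particles, with starting points in an interval of length $w$. For large $T$, outside an event of probability $\exp[-T^c]$,*
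$$\Big|\sum_j\big(I[X_j>r\text{ on }[0,t]]-P\{X_j>r\text{ on }[0,t]\}\big)\Big|\le T^{0.27}$$
*simultaneously for all $t\in[T,2T]$ and all deterministic paths $r$.*

PROOF. We use chaining with brackets. Let $d$ run through the powers of 2 in $[T^{1/4},w]$. Call a trajectory *exceptional* if it moves by more than $w$ before time $2T+1$. For the other trajectories, we may truncate $r$ above and below so that its range has length $O(w)$.

The truncated $r$ lies between $r_d=d\lfloor r/d\rfloor$ and $r_d+d$. Round $t$ and the $O(w/d)$ jump times of $r_d$ to multiples of $1/T$. Declare a trajectory exceptional also if it jumps in one of the grid cells containing these times. Let $\mathcal B_d^-$ be the event that the trajectory is not exceptional and stays above the rounded version of $r_d+d$. Let $\mathcal B_d^+$ be the event that it is exceptional or stays above the rounded version of $r_d$. Then
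$$\mathcal B_d^-\subset\{X>r\text{ on }[0,t]\}\subset\mathcal B_d^+.$$
As $r$ and $t$ vary, there are at most $\exp[C(w/d)\log T]$ such pairs. By Lemma 7(a), each particle falls in $\mathcal B_d^+\setminus\mathcal B_d^-$ with probability at most $CdT^{-1/2}\log T$.

Consider the sum over the particles of $I[\mathcal B_d^-]-I[\mathcal B_{2d}^-]$, or of $I[\mathcal B_d^+\setminus\mathcal B_d^-]$. Its variance is at most $CdT^{0.01}\log T$. For the largest $d$, the sum of $I[\mathcal B_d^-]$ obeys the same bound. By Bernstein's inequality, each of these sums is within $T^{0.265}$ of its mean, except with probability at most $2\exp[-T^{0.004}w/d]$. This allows a union bound over all choices and all $d$.

Now telescope from the largest $d$ to the smallest. For the smallest $d$, the expected number of particles in $\mathcal B_d^+\setminus\mathcal B_d^-$ is $O(T^{0.26}\log T)$. The total error is $O(T^{0.265}\log T)$. □

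For an integer $b\ge1$, put $\mu_b=E(N_1\wedge b)$, $f_b(x)=(N_x-b)_+$, and
$$F_b(t)=\sup_{r\ge\sqrt t}\frac1r\sum_{x\ge1:\ |x-R(t)|\le r}f_b(x).$$

PROPOSITION 3. *Almost surely, for every $b$, as $t\to\infty$,*
$$\mu_b-o(1)\le\rho(t)\le\mu_b+CF_b(t)+o(1),\tag{5.4}$$
*where $C$ is an absolute constant, and*
$$\max_{j\text{ white at }t}h_t(x_j)=o(p(t)).\tag{5.5}$$
*If $\sigma<\infty$, then $\rho(t)\to\mu$ a.s., and the number of black particles at time $t$ is a.s.*
$$\sum_{x\ge1}N_x[1-g_t(x)]+O(t^{0.27}).\tag{5.6}$$

PROOF. Condition on $(N_x)$. We first show that white particles do not have very small survival probabilities. As long as particle $j$ is white, $R$ agrees with the front of the system without $j$, which is independent of $X_j$. Given that front, the associated $g_t(x_j)$ is the probability that $j$ is white at time $t$. So the probability that $j$ is ever white while $g_t(x_j)<x_j^{-3}$ is at most $x_j^{-3}$. This is summable, and each particle eventually turns black. By Lemma 6, for large $t$ every white particle with $x_j\le R(t)+t^{0.51}$ has $g_t(x_j)\ge t^{-4}$.

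Let
$$\mathcal W_t=\{x\ge1:\ |x-R(t)|\le t^{0.51},\ g_t(x)\ge t^{-4}\}.$$
This is an interval containing $R(t)+1$. To its left we have $a_t\le g_t<t^{-4}$, and no white particle starts there. To its right we have $g_t\ge1/2$, and the sum of $(1+N_x)a_t(x)$ over these sites is negligible. Since $p(t)\ge c/\sqrt t$, the sites outside $\mathcal W_t$ contribute $o(1)$ to (5.3) and to $\sum_x(1+N_x)a_t(x)/p(t)$. On $\mathcal W_t$, Lemma 7(b) gives
$$h_t(x)/p(t)\le Ct^{-0.46}.\tag{5.7}$$
Together with the monotonicity of $h_t$, this proves (5.5).

Let $\mathcal C$ be either the collection of the first $b$ particles at each site, or its complement. Order $\mathcal C$ by starting position. For $T$ a power of 2, apply Lemma 8 to every run of consecutive particles of $\mathcal C$ which starts in $[1,T^2]$ and satisfies the hypotheses of that lemma. There are only polynomially many runs, so Borel–Cantelli applies. Splitting into such runs, we find that for large $t$ and all intervals $I$ within distance $t^{0.51}$ of $R(t)$,
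$$\Big|\sum_{j\in\mathcal C,\ x_j\in I}\big(I[j\text{ white at }t]-g_t(x_j)\big)\Big|\le Ct^{0.27}(1+\mathcal Nt^{-0.51}).\tag{5.8}$$
Here $\mathcal N$ is the number of particles of $\mathcal C$ which start within distance $t^{0.51}$ of $R(t)$. By (5.7), the monotonicity of $h_t$, and summation by parts, the contribution of $\mathcal C$ to $\rho(t)$ is
$$\frac1{p(t)}\sum_{j\in\mathcal C,\ x_j\in\mathcal W_t}a_t(x_j)+O\big(t^{-0.19}(1+\mathcal Nt^{-0.51})\big)+o(1).\tag{5.9}$$

For the first collection, $\mathcal N\le3bt^{0.51}$. The function $a_t/p(t)=h_tg_t/p(t)$ is a product of two monotone functions, and by (5.7) its supremum and total variation on $\mathcal W_t$ are $O(t^{-0.46})$. By Hoeffding's inequality and Borel–Cantelli, the sums of $N_x\wedge b-\mu_b$ over subintervals of $\mathcal W_t$ are $O(t^{0.27})$. So (5.9) equals $\mu_b+o(1)$.

For the second collection, $\mathcal Nt^{-0.51}\le F_b(t)$. By Lemma 7(c), (5.9) is at most $CF_b(t)+o(1)$. This proves (5.4).

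Now let $\sigma<\infty$. The theorem of Hsu and Robbins (1947) says that for i.i.d. variables of finite variance and any $\delta>0$, the probabilities that the average of $k$ terms differs from the mean by more than $\delta$ are summable in $k$. Hence the averages of $f_b$ over the blocks $[k^2,(k+1)^2)$ converge a.s. to $Ef_b(1)$.

Since $R(t)\le C_0t$, the positive sites within distance $r\ge\sqrt t$ of $R(t)$ are covered by blocks of total length at most $C_1r$, with $C_1$ depending only on $C_0$. So $\limsup F_b(t)\le C_1Ef_b(1)$. Letting $b\to\infty$ in (5.4) gives $\rho(t)\to\mu$.

In particular, $F_1(t)$ is bounded, so the right-hand side of (5.8) with $b=1$ is $O(t^{0.27})$ for both collections. For large $t$, all particles which start to the left of $R(t)-t^{0.51}$ are black. By Borel–Cantelli and Lemma 6, all those which start to the right of $R(t)+t^{0.51}$ are white. The sum of $g_t(x_j)$ over the former, and of $1-g_t(x_j)$ over the latter, is negligible. This proves (5.6). □

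**6. Proofs of Theorems 1 and 3.**

PROOF OF THEOREM 1. The stated properties of $Z$ were proved in Section 4. Since $Z$ is continuous, it suffices to bound the speed below by $Z(\nu)$ for $\nu<\mu$, and above by $Z(\nu)$ for $\nu>\mu$. Let $R$ be driven by $\Pi$.

*Lower bound.* Let $0<\nu<\mu$. For an integer $s$, let $R^s$ agree with $R$ on $[0,s]$. After time $s$, let it be driven by $\Pi$ with intensity $\nu p/2$, where $p$ is computed from $R^s$.

The law of $R$ on $[0,s]$ is absolutely continuous with respect to that of a Poisson process, because $R$ has an intensity. The law of the $\nu$-process on $[0,s]$ is equivalent to that of a Poisson process, because its intensity is bounded away from 0 and $\infty$ there. Hence the law of the whole path $R^s$ is absolutely continuous with respect to that of the $\nu$-process. So $R^s(t)/t\to Z(\nu)$ a.s.

By (5.4) with $b$ large, there is a.s. an integer $s$ such that $\rho\ge\nu$ on $[s,\infty)$. For this $s$ we have $R\ge R^s$. Thus $\liminf R(t)/t\ge Z(\nu)$.

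*Upper bound.* Let $\nu>\mu$, and fix $k$ and $K$. Let $\mathcal D_i$ be the event that $\rho(t)>\nu$ for some $t\in[\tau_{ik},\tau_{(i+1)k})$. We have $F_b(t)\le3f_b^*(R(t))$. So by (5.4), for large $i$, the event $\mathcal D_i$ requires that $f_b^*(y)>c(\nu-\mu)$ for some $y\in[ik,(i+1)k)$. By (5.1) and the ergodic theorem, such sites $y$ have density at most $CEf_b(1)/(\nu-\mu)$. Since $b$ is arbitrary, the indices $i$ for which $\mathcal D_i$ occurs a.s. have density zero.

Let $T_i$ be the time which the $\nu$-process, started afresh at $\tau_{ik}$ and driven by $\Pi$, needs to make $k$ jumps. By comparison,
$$(\tau_{(i+1)k}-\tau_{ik})\wedge K+KI[\mathcal D_i]\ge T_i\wedge K.$$
The left-hand side is bounded and is known at time $\tau_{(i+1)k}$. Its conditional expectation at time $\tau_{ik}$ is at least $E(T_0\wedge K)$. The strong law for martingales gives
$$\liminf_{n\to\infty}\frac{\tau_n}n\ge\frac1kE(T_0\wedge K)\qquad\text{a.s.}$$
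Let $K\to\infty$ and then $k\to\infty$. By Fatou's lemma, $\liminf\tau_n/n\ge1/Z(\nu)$, with $1/0=\infty$. Thus $\limsup R(t)/t\le Z(\nu)$. □

PROOF OF THEOREM 3. Write the number of black particles as $R(t)+L(t)$. At a jump of $R$, the process $L$ increases by the number of white particles at $R(t-)+1$ other than the one which jumps. By the conditional independence used in (5.3), the compensator of $L$ has density
$$\frac12\sum_{i\ne j\text{ white}}h_t(x_i)h_t(x_j)=(1+o(1))\frac{p(t)^2}2.$$
Here we used (5.5) and $\rho(t)\to1$. The predictable quadratic variation of the compensated process has density at most $1+\rho(t)p(t)$ times this. Since $A(\infty)=\infty$, the strong law for martingales gives $L(t)/A(t)\to1$ a.s.

Put $S(y)=\sum_{x=1}^y(N_x-1)$. By (5.2),
$$\sum_xN_x[1-g_t(x)]=\mathbf E\sum_{x=1}^{\Xi_t}N_x=R(t)+m(t)+\mathbf ES(\Xi_t).$$
Comparison with (5.6) yields the mass balance
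$$m(t)=(1+o(1))A(t)-\mathbf ES(\Xi_t)+O(t^{0.27})\qquad\text{a.s. as }t\to\infty.\tag{6.1}$$

We apply Proposition 2 with $k_n=0$ and $\xi_0=0$. Condition (i) is trivial, and (ii) follows from (4.1) and $\rho(t)\to1$. By Donsker's theorem, $\beta_n(x)=-S(\lfloor nx\rfloor)/\sqrt n$ converges to $\sigma B(x)$.

On $J_{n,K}$ we have $t\le C_Kn^{3/2}$ by (2.5), so $t^{0.27}=o(\sqrt n)$. Moreover, $|\Xi_t-R(t)|\le\max_{[0,t]}|W|$, which exceeds $n^{0.8}$ with $\mathbf P$-probability at most $\exp[-n^c]$. Since $|S(y)|=O(y)$ a.s. and $\beta_n$ has a continuous limit,
$$\mathbf ES(\Xi_t)=S(R(t))+o(\sqrt n)$$
uniformly on $J_{n,K}$, in probability. Now (6.1) shows first that $A(J_{n,K})/\sqrt n$ is tight, and then that (iii) holds.

Therefore $m(\tau_{\lfloor nx\rfloor})/\sqrt n\Rightarrow\xi(x)$, locally uniformly in $x$. By (2.5),
$$n^{-3/2}\tau_{\lfloor nx\rfloor}=2n^{-3/2}\sum_{k\le nx}m(\tau_k-)+o(1)\ \Longrightarrow\ \Theta(x).$$
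The function $\Theta$ is continuous and tends to infinity. It is strictly increasing because $1/\xi$ is locally integrable. Hence the inverses converge as well:
$$n^{-1}R(n^{3/2}s)\Longrightarrow\Theta^{-1}(s),$$
locally uniformly in $s$. Take $n=t^{2/3}$. Finally, for $\sigma=0$ we have $\Theta(x)=(4\sqrt2/3)x^{3/2}$, so $\Theta^{-1}(1)=(9/32)^{1/3}$. □
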